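\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\ia}{\mathfrak a}
\newcommand{\ib}{\mathfrak b}
\newcommand{\ic}{\mathfrak c}
\newcommand{\ip}{\mathfrak p}
\newcommand{\iq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Op}{Op}

\begin{document}

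\title{Milnor invariants and the A-B slice problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homotopically essential link has no nondegenerate $A$-$B$ slicing, whatever decompositions of the $4$-ball are used. Nondegeneracy is a homological condition which holds whenever the slicing solves the associated surgery problem. The same argument proves Freedman's conjecture that the zero surgery on the Whitehead double of the Borromean rings bounds no $4$-manifold homotopy equivalent to a wedge of three circles. It also shows that the Borromean rings are not round handle slice.
\end{abstract}

\maketitle

\section{Introduction}

Topological surgery works in dimension four over good fundamental groups \cite{FQ}. Freedman conjectured \cite{F1} that it fails over free groups, and he singled out a problem which should have no solution. It asks for a $4$-manifold, homotopy equivalent to a wedge of three circles, bounded by the zero surgery on the Whitehead double of the Borromean rings.

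The $A$-$B$ slice problem \cite{F2,FL} removes the doubling from this question. Given a link $L$, one chooses a decomposition $D^4=A_i\cup B_i$ for each component. One then tries to make all the pieces disjoint by homeomorphisms of the ball, attaching them along $L$ and a parallel copy of $L$. We call a solution a \emph{slicing}. The complement of the pieces can be glued to itself, and the resulting $4$-manifold $M$ is the candidate solution of the surgery problem. The slicing is \emph{nondegenerate} if $H_2(M;\Q)=0$, or more generally if $H_2$ vanishes for one of the rank one local systems of definition \ref{def:filling}. Every slicing for which $M$ is homotopy equivalent to a wedge of circles is nondegenerate.

Extending the work of Freedman and Lin \cite{FL}, Krushkal \cite{K1} proved that a homotopically essential link has no slicing by \emph{model} decompositions. He later treated other special families \cite{K3,K4}. Two results explain why the general case resisted these methods. The pieces can be made disjoint if the embeddings need not extend over the ball \cite{K2}, and the problem has a solution up to link homotopy \cite{FK}. Our main result places no restriction on the decompositions.

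\begin{theorem}\label{thm:main}
Let $L$ be a homotopically essential link in $S^3$. Then $L$ has no nondegenerate $A$-$B$ slicing, for any decompositions $D^4=A_i\cup B_i$.
\end{theorem}

The theorem of \cite{K1} needs no homological hypothesis, so it is not formally a special case of this one, and we do not exclude degenerate slicings. For the surgery problem the hypothesis costs nothing, and the proof settles Freedman's conjecture. Write $Wh(L)$ for an untwisted Whitehead double of $L$, with any signs of the clasps, $\mathcal S^0$ for zero surgery, and $F_n$ for the free group of rank $n$.

\begin{cor}\label{cor:wh}
Let $L$ be a homotopically essential $n$-component link with zero linking numbers. If $M$ is a compact oriented topological $4$-manifold with $\partial M=\mathcal S^0(Wh(L))$ and $H_2(M;\Q)=0$, then no epimorphism $\pi_1\partial M\to F_n$ extends over $\pi_1M$. In particular $Wh(L)$ is not freely slice, and $\mathcal S^0(Wh(L))$ bounds no compact $4$-manifold homotopy equivalent to $\vee^nS^1$.
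\end{cor}

Thus surgery fails for $F_3$. In the other direction, Whitehead doubles of the links called homotopically trivial$^+$ in \cite{FT} are freely slice. In the smooth category, Levine \cite{L} showed that the positive Whitehead double of the Borromean rings is not slice. The proof also answers the round handle problem of \cite{FK,KPT}.

\begin{cor}\label{cor:rh}
A homotopically essential link with zero linking numbers is not topologically round handle slice.
\end{cor}

The closest earlier work is the pair of recent preprints \cite{O1,O2}, which construct disk embedding problems without solutions. It is deduced in \cite{O1} that $F_2$ is not good, and that the surgery and $s$-cobordism conjectures cannot both hold. These examples are built to have at least five cutting hypersurfaces and a large family of triple commutator relations among independently conjugated generators. The obstruction used there depends on these relations. To our knowledge the Borromean rings had remained open.

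Our reduction to algebra in section \ref{sec:pot} follows the scheme of \cite{O1,O2}. One assigns Chern--Simons potentials to the cuts, makes them algebraic, finds a graph on which their sum vanishes, and reduces modulo $p$. The use of differential forms truncated by $p$th powers also appears there. We prove all the statements we need, since our potentials must be conjugation invariant and must include a term for the link exterior.

The main new ingredient is the obstruction of section \ref{sec:obs}, for which a single Milnor invariant suffices. The two sides of a cut are copies of the same $3$-manifold, so a function of the variables on both sides is the kernel of an operator. The operators that arise preserve a lattice over $\F_p[[\hbar]]$, so their polar parts are nilpotent. A Milnor invariant would produce a polar part with nonzero trace.

\section{Surgery and nondegenerate slicings}\label{sec:top}

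Let $L=(l_1,\dots,l_n)$ be a link and $(l_1',\dots,l_n')$ an untwisted parallel copy. Denote by $E$ the exterior of their union, and by $T_i^+,T_i^-$ its boundary tori around $l_i,l_i'$.

\begin{definition}[\cite{F2,FL}]
A \emph{decomposition} $D^4=A\cup B$ is a splitting into two compact smooth codimension zero submanifolds which meet along their common frontier $\partial^-A=\partial^-B$, and whose intersections $\partial^+A,\partial^+B$ with $S^3$ are the solid tori of the genus one Heegaard splitting. An \emph{$A$-$B$ slicing} of $L$ consists of decompositions $(A_i,B_i)$ and orientation preserving homeomorphisms $\phi_i,\psi_i$ of $D^4$, $1\le i\le n$, with the following properties. The $2n$ sets $\phi_iA_i,\psi_iB_i$ are disjoint, and $\phi_i\partial^+A_i$, $\psi_i\partial^+B_i$ are tubular neighborhoods of $l_i$, $l_i'$.
\end{definition}

The next definition covers all three statements of the introduction.

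\begin{definition}\label{def:filling}
A \emph{closure} of $E$ is an oriented $3$-manifold obtained by identifying each pair $T_i^\pm$ to a torus $T_i$, so that the longitudes $\alpha_i$ of $l_i$ and $\beta_i$ of $l_i'$ form a basis of $H_1(T_i;\Z)$. A \emph{filling} is a compact connected oriented topological $4$-manifold $M$ bounded by a closure, together with disjoint, connected, properly embedded, bicollared $3$-manifolds $Y_i$ with $\partial Y_i=T_i$.

For $t\in(\Q^\times)^n$ let $\Q_t$ be the rank one local system on $M$ with monodromy $t_i$ across $Y_i$. The filling is \emph{nondegenerate} if $H_2(M;\Q_t)=0$ for some $t$.
\end{definition}

A slicing determines a filling. Take the closure of the complement of the pieces in $D^4$, glue $\phi_i\partial^-A_i$ to $\psi_i\partial^-B_i$ by $\psi_i\phi_i^{-1}$, and keep the component with boundary. The $3$-manifold $Y_i$ is the component of $\partial^-A_i$ with boundary, and $\alpha_i,\beta_i$ are the standard curves on the Heegaard torus. A slicing is nondegenerate when this filling is.

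\begin{theorem}\label{thm:filling}
If $L$ is homotopically essential and has zero linking numbers, then no closure of $E$ has a nondegenerate filling.
\end{theorem}

\begin{proof}[Proof of theorem \ref{thm:main}]
In a slicing, Alexander duality shows that one of $l_i,l_i'$ is rationally null-homologous in its piece \cite{FL}. The pieces are disjoint, so the linking numbers of $L$ vanish and theorem \ref{thm:filling} applies.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:wh}]
First we check that $N=\mathcal S^0(Wh(L))$ is a closure of $E$. The Whitehead link comes from the Borromean rings by $\pm1$ surgery on a component, and zero surgery on the Borromean rings is the $3$-torus. Hence zero surgery on the Whitehead curve in a solid torus is obtained from $\Sigma\times S^1$, with $\Sigma$ a punctured torus, by $\pm1$ surgery on a nonseparating curve $c\subset\Sigma$. Here $\partial\Sigma$ is the meridian and $S^1$ the longitude of the solid torus. This surgery amounts to cutting along $c\times S^1$ and regluing by a Dehn twist along $c$. The cut manifold is the exterior of two parallel cores of the solid torus. After the twist their longitudes intersect once, as required.

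Collars of the tori $T_i$ define a map $N\to\vee^nS^1$ which is onto on $\pi_1$. Since $H_1N=\Z^n$ and free nilpotent groups are Hopfian, any epimorphism $\pi_1N\to F_n$ is an isomorphism on lower central quotients. Its kernel is therefore the intersection of the lower central series, and any two such epimorphisms differ by an automorphism of $F_n$. If one of them extends over $\pi_1M$, then the map $N\to\vee^nS^1$ extends over $M$. Transversality \cite[Chapter 9]{FQ} gives the $Y_i$, after closed components are discarded. This contradicts theorem \ref{thm:filling}.

The exterior of free slice disks would be such an $M$. So would a manifold $M\simeq\vee^nS^1$ with boundary $N$. Indeed, duality gives $H_1(M,N;\Z F_n)=0$, so $\pi_1N\to\pi_1M$ is onto, and in particular $M$ is orientable.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:rh}]
The oriented manifold $R(L)$ of \cite{KPT} is $D^4$ with round handles $S^1\times D^2\times D^1$. The $i$th one is attached with zero framings along a small meridian of $l_i$ and along $l_i'$. The link is round handle slice if it bounds disjoint locally flat disks in $R(L)$. Let $M$ be the exterior of such disks.

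Integer surgery on $l_i$, followed by the removal of a meridian, gives back the exterior of $l_i$. So $\partial M$ is a closure of $E$, in which the meridian of $l_i$ is glued to the longitude of $l_i'$. The meridians of the disks thus vanish in $H_1M$, and $\Z^n=H_2R(L)\to H_2(R(L),M)=\Z^n$ is an isomorphism. Since $H_3(R(L),M)=0$, we get $H_2M=0$. The factors $D^1$ define a map $M\to\vee^nS^1$, and transversality again gives a nondegenerate filling.
\end{proof}

From now on we suppose that $M$ is a counterexample to theorem \ref{thm:filling}. Homology of spaces has rational coefficients. By Milnor's theorem \cite{M}, some $\bar\mu$-invariant of $L$ with distinct indices is nonzero. Let $k\ge3$ be the least length of such an invariant, and number the components so that $\bar\mu(1,\dots,k)\ne0$.

Cut $M$ along the $Y_i$ to get a connected manifold $X$. Orient $Y_i$ so that
\[
\partial X=E\cup\bigcup_i\,(Y_i^+\cup-Y_i^-),
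\]
and let $\iota_\pm\colon\bigsqcup Y_i\to X$ be the two inclusions. We write $\gamma^\pm=\iota_\pm\gamma$, and let $t$ act on $H_*Y_i$ as $t_i$. By the Mayer--Vietoris sequence, $H_2(M;\Q_t)=0$ means that $\iota_+-t\iota_-$ is injective on $H_1$ and surjective on $H_2$. These conditions are Zariski open, so we may assume them for both $t$ and $t^{-1}$.

Replace $X$ by a homotopy equivalent finite simplicial complex containing $\partial X$, with $Y_i^\pm$ triangulated alike. Attach $2$-cells along loops representing a basis of the cokernel of $\iota_+-t\iota_-$ on $H_1$. This does not change $H_2$. We now have
\begin{equation}\label{eq:hom}
\iota_+-t\iota_-\ \text{is bijective on }H_1,\qquad
t\iota_+-\iota_-\ \text{is surjective on }H_2,\qquad [\partial X]=0\in H_3X.
\end{equation}

The kernel of $H_1T_i\to H_1Y_i$ is a line, and $\alpha_i^+=\beta_i^-=0$ in $H_1E$. If this line were spanned by neither $\alpha_i$ nor $\beta_i$, then both $\iota_\pm$ would kill the nonzero image of $H_1T_i$, contrary to \eqref{eq:hom}. Exchanging $l_i$ and $l_i'$ if necessary, we assume $\alpha_i=0$ in $H_1Y_i$. Complete $\beta_i$ to a basis of $H_1Y_i$ by loops $\gamma_{ij}$. Then
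\begin{equation}\label{eq:basis}
\text{the classes }\beta_i^+\text{ and }\gamma_{ij}^+-t_i\gamma_{ij}^-\text{ form a basis of }H_1X .
\end{equation}
Base $Y_i$ at a point of $T_i$, and join the copies of these points to a basepoint of $E$ by a tree of arcs. Choose the arcs so that the based longitudes of $l_i,l_i'$ agree up to orientation, and their based meridians multiply to a meridian of $L$.

\section{Potentials and link systems}\label{sec:pot}

This section turns the filling into an identity of power series. Put $\g=\mathfrak{gl}_k$, and let $e_1,\dots,e_k$ be the matrix units $e_{12},e_{23},\dots,e_{k1}$. For each $i$ let $a_i,b_i,b_i'$ be $k\times k$ matrices of variables, and let $v_i,v_i',w_i$ be tuples of such matrices, all of the same length. A matrix lies in an ideal if its entries do. Let $J_i$ be the ideal generated by $a_i,b_i$, and put $\ic=\sum J_i$.

\begin{definition}\label{def:system}
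A \emph{link system} over a field consists of nonzero scalars $t_i$, power series $W_i(v_i,b_i)$, and a polynomial $V(a,b)$. Each $W_i$ has order at least $3$ and is annihilated by $\g$, acting by infinitesimal simultaneous conjugation. The polynomial $V$ satisfies:
\begin{itemize}
\item[(V1)] Every monomial has degree at least $3$, and every monomial of degree less than $k$ lies in some $J_i^2$.
\item[(V2)] The part of degree one in $(a_i,b_i)$ for $i\le k$ and of degree zero for $i>k$ is $h(m_1,\dots,m_k)$. Here $m_i=\pm a_i\pm b_i$ for some signs, $h$ is multilinear, and $h(e_1,\dots,e_k)\ne0$.
\end{itemize}
Set
\begin{equation}\label{eq:Phi}
\Phi_i=W_i(v_i,b_i)-W_i(v_i',b_i')+\tr(a_ib_i'),\qquad \Phi=\sum_i\Phi_i+V .
\end{equation}
A \emph{solution} is a tuple $\zeta(w,a,b)$ of power series without constant terms such that the substitution $(v',b')=\zeta$, $v=w+tv'$ sends $\Phi$ into $\ic^{k+1}$.
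\end{definition}

\begin{propos}\label{prop:system}
A counterexample to theorem \ref{thm:filling} gives a link system over $\F_p$ which has a solution, for all sufficiently large primes $p$.
\end{propos}

\subsection{The Chern--Simons potential}
In this section $R$ is a complete Noetherian local $\Q$-algebra with residue field $\Q$, and $\m$ denotes the maximal ideal of the local ring at hand. Representations take values in $GL_k(R)$ and are trivial modulo $\m$.

Let $Z$ be a finite connected complex, with a finite presentation of $\pi_1Z$. Choose relators whose abelianizations form a basis of the rational span of all the abelianized relators. They define a conjugation invariant subscheme $U_Z$ of a power of $GL_k$. It is smooth at the trivial representation, with cotangent space $H_1Z\otimes\g^*$. Let $\cO_Z$ be its local ring there and $R_Z$ the completion. The other relators generate an ideal $I_Z\subset\m^2$, and $R_Z/I_Z$ carries the universal representation $\rho$. For each loop $\gamma$ that we use, we fix a word representing it, so that $\rho(\gamma)$ is a matrix over $\cO_Z$.

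Let $\Omega^*(Z)$ be the piecewise polynomial rational forms \cite{S}. They compute rational cohomology, satisfy Stokes' theorem, and restrict onto the forms of any subcomplex. A \emph{connection} is an element $\theta\in\Omega^1(Z)\mathbin{\hat\otimes}(\g\otimes\m)$, with curvature $\kappa=d\theta+\theta^2$. Holonomy identifies flat connections, modulo gauge transformations equal to $1$ at the basepoint, with representations; see \cite{S,GM}. The form $\cs(\theta)=\tr(\frac12\theta\,d\theta+\frac13\theta^3)$ satisfies $d\cs(\theta)=\frac12\tr\kappa^2$.

Let $P$ be $Y_i$ or $E$. Each boundary torus has a basis $(\xi,\eta)$ with $\xi=0$ in $H_1P$. It is $(\alpha_i,\beta_i)$ on $\partial Y_i$ and on $T_i^+\subset\partial E$, and it is $(\beta_i,\alpha_i)$ on $T_i^-\subset\partial E$. Fix closed $1$-forms $\omega_{\alpha_i},\omega_{\beta_i}$ on $T_i$ dual to $\alpha_i,\beta_i$. Put $\epsilon=\int\omega_\xi\wedge\omega_\eta=\pm1$, using the boundary orientation. Orient $\alpha_i$ so that $\epsilon=-1$ on $\partial Y_i$. Then $\epsilon=1$ on all the tori of $\partial E$.

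A connection on $P$ is \emph{adapted} if it equals $x\omega_\xi+y\omega_\eta$ on each boundary torus, for some $x,y\in\g\otimes\m$, and, when $P=E$, vanishes on the tree. Define
\[
S_P(\theta)=\int_P\cs(\theta)-\sum_{\rm tori}\frac\epsilon2\tr(xy).
\]
For a variation through adapted connections, Stokes' theorem gives
\begin{equation}\label{eq:var}
\delta S_P=\int_P\tr(\delta\theta\wedge\kappa)-\sum_{\rm tori}\epsilon\tr(x\,\delta y).
\end{equation}

\begin{lem}\label{lem:cs}
Let $\rho$ be a representation of $\pi_1P$ over $R/I$. For each boundary torus choose lifts $x,y$ of $\log\rho(\xi),\log\rho(\eta)$ to $R$. There is an adapted connection $\theta$ with these boundary values which is flat modulo $I$ with holonomy $\rho$. The class of $S_P(\theta)$ modulo $I^2$ depends only on $\rho$ and the matrices $y$.
\end{lem}

\begin{proof}
Take a flat connection over $R/I$ with holonomy $\rho$. On the connected subcomplex formed by the tori and the tree it is gauge equivalent to the prescribed connection. Extend the gauge transformation over $P$, apply it, and lift the result to $R$ relative to the subcomplex.

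Two choices of $\theta$ differ modulo $I$ by a gauge transformation equal to $1$ on this subcomplex. Lift it to $\exp u$ with $u=0$ there. By \eqref{eq:var} and the Bianchi identity, $S_P$ is constant along the path of gauge transformations $\exp(su)$. We may therefore assume that the two connections agree modulo $I$. Along the segment joining them $\delta\theta$ and $\kappa$ lie in $I$, and $\delta y=0$. Now apply \eqref{eq:var}.
\end{proof}

On $R_{Y_i}$ use the coordinates $v_i=(\rho(\gamma_{ij})-1)_j$ and $b_i=\log\rho(\beta_i)$. On $R_E$ use $a_i=\log\rho(\alpha_i^-)$ and $b_i=\log\rho(\beta_i^+)$. Apply the lemma to the universal representations, with $x=\log\rho(\xi)$ and $y=\log\rho(\eta)$. This gives the \emph{potentials}
\[
W_i=S_{Y_i}\in\Q[[v_i,b_i]],\qquad V=S_E\in\Q[[a,b]].
\]
Take gradients with respect to the trace form. Formula \eqref{eq:var} shows that, modulo $I_{Y_i}$ or $I_E$,
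\begin{equation}\label{eq:grad}
\frac{\partial W_i}{\partial v_i}\equiv0,\quad
\frac{\partial W_i}{\partial b_i}\equiv\log\rho(\alpha_i),\quad
\frac{\partial V}{\partial b_i}\equiv-\log\rho(\alpha_i^+),\quad
\frac{\partial V}{\partial a_i}\equiv-\log\rho(\beta_i^-).
\end{equation}
The curves appearing here are null-homologous, so the potentials have order at least $3$. By lemma \ref{lem:cs}, $W_i$ is invariant modulo $I_{Y_i}^2$ under conjugation by $GL_k(\Q)$.

\begin{lem}\label{lem:V}
The series $V$ satisfies (V1) and (V2).
\end{lem}

\begin{proof}
Put $Q=R_E/(\ic^k+\sum J_i^2)$. The ideal $J_i+\ic^{k-1}$ has square zero in $Q$, so the matrices congruent to $1$ modulo it form an abelian group $G_i$.

By \cite{M}, the group of $L$ modulo its $k$th lower central subgroup is the free nilpotent group on meridians $g_i$, modulo relations $[g_i,\lambda_i]=1$. Here $\lambda_i$ is a word representing the longitude, and in our case it is a product of commutators. In its Magnus expansion, discard the monomials containing the index $i$ or a repeated index. What remains is
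\[
1+\sum\bar\mu(j_1,\dots,j_{k-1},i)\,(g_{j_1}-1)\cdots(g_{j_{k-1}}-1)+\text{terms of higher degree}.
\]
Consequently, for any matrices $g_j\in G_j$ we have $\lambda_i(g)\in G_i$, and all the relations hold. The manifold $E$ is the exterior of $L$ with copies of $(\text{pair of pants})\times S^1$ attached. So any factorizations $g_i=g_i^+g_i^-$ in $G_i$ give a representation of $\pi_1E$, sending the meridians of $l_i,l_i'$ to $g_i^\pm$.

By the definition of a closure, $\beta_i^+$ and $\alpha_i^-$ are sent to $(g_i^+)^{\pm1}\lambda_i(g)^{c_i}$ and $(g_i^-)^{\pm1}\lambda_i(g)^{c_i'}$, for some integers $c_i,c_i'$. A change of $g$ in $\ic^j$ changes $\lambda_i(g)$ only in $\ic^{j+1}$. By successive approximation we can therefore choose $g_i^\pm\in G_i$ so that these two matrices are $1+b_i$ and $1+a_i$. This representation is classified by the quotient map $R_E\to Q$, which therefore kills $I_E$. Moreover $g_j-1\equiv m_j$ modulo $\ic^2$, where $m_j=\pm a_j\pm b_j$.

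By \eqref{eq:grad}, both $\partial V/\partial a_i$ and $\partial V/\partial b_i$ are equal in $Q/J_i$, up to sign, to
\[
\sum\bar\mu(j_1,\dots,j_{k-1},i)\,m_{j_1}\cdots m_{j_{k-1}} .
\]
This determines all monomials of $V$ of degree at most $k$ which lie in no $J_i^2$, and (V1) follows. Taking $i=k$ and choosing the signs in $m_k$ suitably, we find
\[
h=\sum\bar\mu(j_1,\dots,j_{k-1},k)\tr(m_{j_1}\cdots m_{j_{k-1}}m_k),
\]
summed over the orderings of $1,\dots,k-1$. Thus $h(e_1,\dots,e_k)=\bar\mu(1,\dots,k)\neq0$.
\end{proof}

\subsection{The cut $4$-manifold}
Let $\rho$ be the universal representation of $\pi_1X$, and put $I=I_X$. Consider the following matrices over $R_X$:
\begin{equation}\label{eq:point}
\begin{gathered}
v_i=(\rho(\gamma_{ij}^+)-1)_j,\qquad v_i'=(\rho(\gamma_{ij}^-)-1)_j,\\
b_i=\log\rho(\beta_i^+),\qquad b_i'=\log\rho(\beta_i^-),\qquad a_i=\log\rho(\alpha_i^-).
\end{gathered}
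\end{equation}
By \eqref{eq:basis}, $R_X=\Q[[w,b]]$ with $w=v-tv'$. The substitutions \eqref{eq:point} lift the maps which classify the restrictions of $\rho$ to $Y_i^\pm$ and $E$. In particular they send $I_{Y_i}$ and $I_E$ into $I$. Define $\Phi$ by \eqref{eq:Phi}. The next lemma is our version of the two ideal identities of \cite{O1}.

\begin{lem}\label{lem:glue}
After the substitution \eqref{eq:point}, we have $\Phi\in I^2$ and $\partial\Phi/\partial a,\ \partial\Phi/\partial b'\in I$. The entries of $t\,\partial\Phi/\partial v+\partial\Phi/\partial v'$ generate $I$.
\end{lem}

\begin{proof}
As in lemma \ref{lem:cs}, choose a connection $\theta$ on $X$ which is flat modulo $I$ with holonomy $\rho$, vanishes on the tree, and equals $\log\rho(\alpha_i^\pm)\,\omega_{\alpha_i}+\log\rho(\beta_i^\pm)\,\omega_{\beta_i}$ on $T_i^\pm$. Express $\int_{\partial X}\cs(\theta)$ in terms of the functionals $S_P$. The two boundary terms at $T_i^+$ cancel, and those at $T_i^-$ add up to $\tr(a_ib_i')$. So lemma \ref{lem:cs} gives $\Phi\equiv\int_{\partial X}\cs(\theta)$ modulo $I^2$. By \eqref{eq:hom} this is the integral of $\frac12\tr\kappa^2$ over a $4$-chain, so it lies in $I^2$. The assertion about $\partial\Phi/\partial a$ and $\partial\Phi/\partial b'$ follows from \eqref{eq:grad}.

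By the Bianchi identity $\kappa$ is closed modulo $\m I$. It defines a class
\[
o\in H^2X\otimes\g\otimes I/\m I .
\]
This class is unchanged by gauge transformations and by changes of $\theta$ in $I$. So it depends only on $\rho$, and the same holds on subcomplexes. Its coefficients span $I/\m I$. Otherwise $o$ would vanish modulo an ideal $I'$ with $\m I\subset I'\subsetneq I$, and $\rho$ would lift to $R_X/I'$. Universality would give a section of $R_X/I'\to R_X/I$. The section is onto because $I\subset\m^2$, and this forces $I'=I$.

For the connection $\theta_i$ defining $W_i$, formula \eqref{eq:var} reads $\partial W_i/\partial v_i=\int_{Y_i}\tr(\partial_{v_i}\theta_i\wedge\kappa_i)$. Modulo $\m$ the forms $\partial_{v_i}\theta_i$ are closed, vanish on $T_i$, and give a basis of $H^1(Y_i,T_i)\otimes\g$. Hence, modulo $\m I$, the entries of $t\,\partial\Phi/\partial v+\partial\Phi/\partial v'$ are the pairings of these bases with $(t\iota_+^*-\iota_-^*)o$. By Poincar\'e duality and \eqref{eq:hom} they span $I/\m I$. Nakayama's lemma completes the proof.
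\end{proof}

\subsection{Algebraic potentials}
The denominators of $W_i$ may involve all primes, so we replace $W_i$ by an algebraic series; compare the replacement lemma of \cite{O1}. Fix $Y=Y_i$ and drop the index. Let $\ia\subset\cO_Y$ be the ideal generated by $I_Y$, $\rho(\alpha)-1$ and $\rho(\beta)-1$.

\begin{lem}\label{lem:alg}
There is a conjugation invariant algebraic power series $\widetilde W(v,b)$ congruent to $W$ modulo $I_Y^2+\ia^{k+2}$.
\end{lem}

\begin{proof}
Write $\cO=\cO_Y$, $R=R_Y$, $I=I_Y$. Take a primary decomposition $\ia^{k+2}=\bigcap\iq_j$ in $\cO$, with primes $\ip_j$. Choose $q>k+2$ so that $\ip_j^{q-1}\subset\iq_j$ for all $j$.

\emph{The differential is algebraic.} Put $A=\cO/\ia^q$. The matrices $x=\log\rho(\alpha)$ and $y=\log\rho(\beta)$ are defined over $A$ and have nilpotent entries. Consider the piecewise polynomial sections of the flat bundle on $Y$ given by $\rho$ over $A/I$. They form a finitely generated projective module over $\Omega^0(Y)\otimes A/I$, because the barycentric coordinates sum to $1$ and the module becomes free when any one of them is inverted. Over $T$ it has a frame in which the connection is $x\omega_\alpha+y\omega_\beta$. This frame is polynomial, since $x,y$ are nilpotent.

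The ideal $I$ is nilpotent in $A$, so the module and the frame over $T$ lift to $A$. Give the lifted module a connection $\nabla$ over the differential algebra $\Omega^*(Y)\otimes\Omega^*_{A/\Q}$. We require that its component along $Y$ reduce to the flat connection, and that $\nabla=d+x\omega_\alpha+y\omega_\beta$ over $T$. This is possible since the module is projective and forms on $T$ extend over $Y$. Its curvature defines
\[
\chi=\tfrac12\int_Y\tr\kappa_\nabla^2\ \in\ \Omega^1_{A/\Q}.
\]
Over the completion $R/\ia^q$, the frame extends to a frame on $Y$ which is constant modulo $\m$. In this frame the component of $\nabla$ along $Y$ is an adapted connection $\theta$. By Stokes' theorem $\chi$ is, up to sign, the sum of $d\int_Y\cs(\theta)$ and a multiple of $\tr(x\,dy-y\,dx)$. So $dS_Y(\theta)$ comes from $\Omega^1_{A/\Q}$.

Let $W'\in R$ lift $S_Y(\theta)$. By lemma \ref{lem:cs}, $W'\equiv W$ modulo $I^2+\ia^q$. The partial derivatives of $W'$ with respect to regular parameters of $\cO$ lie in $\cO+\ia^{q-1}R$.

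\emph{Integration.} In characteristic zero, a power series without constant term lies in the radical of its Jacobian ideal. By \eqref{eq:grad}, $W$ and hence $W'$ lie in $\sqrt{\ia R}$. Let $\ip=\ip_j$. Since $\cO$ is excellent, $\ip R$ is a radical ideal, so $W'\in\ip R$.

Choose regular parameters $z_l$ of $\cO_\ip$, and derivations $\partial_l$ of $\cO_\ip$ dual to them. The derivation $\mathcal E=\sum z_l\partial_l$ extends to $R'=R\otimes_\cO\cO_\ip$, and $\mathcal E-s$ maps $\ip^sR'$ into $\ip^{s+1}R'$. Therefore
\[
\prod_{s=1}^{q-2}(1-\mathcal E/s)\,W'\in\ip^{q-1}R'.
\]
The subspace $\cO_\ip+\ip^{q-1}R'$ contains $\mathcal EW'$ and is preserved by $\mathcal E$. It follows that it contains $W'$.

Consider the injection $\cO/\ia^{k+2}\to\prod_j\cO_{\ip_j}/\iq_j\cO_{\ip_j}$. We have shown that after tensoring with $R$, the image of $W'$ has the form $f\otimes1$. Since $R$ is faithfully flat over $\cO$, the element $f$ vanishes in the cokernel. So $f$ comes from an element of $\cO$, again denoted $f$, and $W'\equiv f$ modulo $\ia^{k+2}R$.

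\emph{Invariance.} The class of $f$ in $\cO/(I^2+\ia^{k+2})$ is conjugation invariant, because that of $W$ is. Let $B$ be the image of the coordinate ring $\Q[U_Y]$ in this quotient. The ideal $\{u\in B:uf\in B\}$ is invariant, and it contains an element with value $1$ at the trivial representation. The Reynolds operator of $GL_k$ gives an invariant such element $u$. It also lifts $u$ and $uf$ to invariants in $\Q[U_Y]$. Replacing $f$ by the quotient of these lifts, we may assume that $f$ is invariant.

Now $f$ is an algebraic power series in $v$ and $\rho(\beta)-1=e^b-1$. Replace $e^b$ by its Taylor polynomial of degree $k+1$ to obtain $\widetilde W$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:system}]
Substitute $v=w+tv'$, and regard $\Phi$ as a series in $z=(v',b')$ over the ring $R=\Q[[w,a,b]]/\ic^{k+1}$, where $a$ is again an independent variable. Let $z_0(w,b)$ and $a_0(w,b)$ be the values of $z$ and $a$ in \eqref{eq:point}. Put $\ib=I_XR+(a-a_0)$.

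Lemma \ref{lem:glue} and Taylor expansion in $a$ give $\Phi(z_0)\in\ib^2$. At $z_0$, the derivatives with respect to $v'$ generate $I_XR$, and the derivative with respect to $b'$ is $a-a_0$ modulo $I_XR$. So the derivatives with respect to $z$ generate $\ib$.

Let $\widetilde\Phi$ be formed from the $\widetilde W_i$ and the truncation of $V$ in degree $k$. By lemmas \ref{lem:V} and \ref{lem:alg} these data form a link system over $\Q$. Modulo $\ib+\ic$ the restriction of $\rho$ to $E$ is trivial, since its coordinates $a_0,b$ vanish. Hence both substitutions $R_{Y_i}\to R$ send $\ia$ into $\ib+\ic$, and they send $I_{Y_i}$ into $\ib$. The difference $\widetilde W_i-W_i$ lies in $I_{Y_i}^2+\ia^{k+2}$, and its derivatives lie in $\m I_{Y_i}+\ia^{k+1}$. As $\ic^{k+1}=0$, these map into $\ib^2$ and $\m\ib$ respectively. Thus $\widetilde\Phi(z_0)\in\ib^2$, and the $z$-derivatives of $\widetilde\Phi$ at $z_0$ still generate $\ib$.

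Suppose inductively that $\widetilde\Phi(z_j)\in\m^j\ib^2$ and that the derivatives at $z_j$ generate $\ib$. Choose $\delta\in\m^j\ib$ with $\widetilde\Phi(z_j)+\delta\cdot\partial_z\widetilde\Phi(z_j)=0$, and put $z_{j+1}=z_j+\delta$. The second $z$-derivatives lie in $\m$, since the $\widetilde W_i$ have order at least $3$. So $\widetilde\Phi(z_{j+1})\in\m^{j+1}\ib^2$, and the first derivatives change by elements of $\m\ib$. The limit of the $z_j$, lifted to $\Q[[w,a,b]]$, is a solution over $\Q$.

The condition $\widetilde\Phi(\zeta)\in\ic^{k+1}$ is an equation given by algebraic power series. Its unknowns are $\zeta$ and the coefficients of the generators of $\ic^{k+1}$. By Artin approximation \cite{A,Ro}, such an equation with a formal solution has an algebraic solution with the same constant terms. An algebraic power series over $\Q$ is a component of the solution of a polynomial system with invertible Jacobian, so its denominators involve only finitely many primes (Eisenstein's theorem). The system and its solution can therefore be reduced modulo any large prime, with the $t_i$ and $h(e_1,\dots,e_k)$ remaining nonzero.
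\end{proof}

\section{An obstruction for arbitrary decompositions}\label{sec:obs}

In view of proposition \ref{prop:system}, the following lemma proves theorem \ref{thm:filling}, and with it the results of the introduction.

\begin{lem}\label{lem:main}
If $p>k\ge3$, then no link system over $\F_p$ has a solution.
\end{lem}

\begin{proof}
Suppose that $\zeta$ is a solution.

\smallskip
\emph{Step 1. Truncated forms and exponentials.}
For a finite set of variables $u$, put $C(u)=\F_p[u]/(u_j^p)$ and $\Omega(u)=C(u)\otimes\Lambda(du)$. Every element of the maximal ideal of $C(u)$ has zero $p$th power, so substitutions without constant terms act on these algebras. The cohomology of $(\Omega(u),d)$ is the exterior algebra on the classes $u_j^{p-1}du_j$. Write $\int_u$ for the coefficient of $\prod_ju_j^{p-1}du_j$. It vanishes on exact forms.

Let $f$ be a series of order at least $2$, with monomial terms $f_\nu$. Put
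\[
\Exp(f)=\prod_\nu\ \sum_{j=0}^{p-1}\frac{f_\nu^{\,j}}{j!\,\hbar^j}=1+\frac f\hbar+\cdots\ \in C(u)[\hbar^{-1}].
\]
Since $f_\nu$ has degree at least $2$, we have $f_\nu^{p-1}df_\nu=0$. Hence $\hbar\,d\Exp(f)=\Exp(f)\,df$. This equation and the value $1$ at the origin determine $\Exp(f)$, because closed functions are constant. So $\Exp$ turns sums into products and commutes with substitutions.

Let $C_i=\Omega(v_i,v_i')\otimes C(a_i,b_i)$. From now on $a$ and $b$ are parameters, and $d$ acts only on the other variables. Define a finitely generated $\F_p[[\hbar]]$-module
\[
\cA_i=\Big\{\int_{b_i'}\Exp(\Phi_i)\,\omega\ :\ \omega\in(C_i\otimes\Omega(b_i'))[[\hbar]]\Big\}\subset C_i((\hbar)).
\]
It is graded by form degree. It is preserved by $\g$, acting by Lie derivatives in all the variables, since $\Exp(\Phi_i)$ and $\int_{b_i'}$ are invariant.

Let $g_j$ be the entries of $(v',b')-\zeta(v-tv',a,b)$, and put $\Gamma=\prod_jg_j^{p-1}dg_j$. This form is closed, and $g_j\Gamma=0$. By the definition of a solution, $\sum\Phi_i\equiv-V'$ modulo the $g_j$, where $V'$ is a series in $v-tv',a,b$ congruent to $V$ modulo $\ic^{k+1}$. Hence $\prod_i\Exp(\Phi_i)\,\Gamma=\Exp(-V')\,\Gamma$. Integrating over $b'$ gives
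\begin{equation}\label{eq:Theta}
\Theta:=\Exp(-V')\int_{b'}\Gamma\ \in\ \cA_1\otimes\dots\otimes\cA_n,
\end{equation}
where the tensor product is over $\F_p[[\hbar]]$.

Let $\Gamma_0\in\Omega(v,v')$ be the value of $\int_{b'}\Gamma$ at $a=b=0$. It is closed. For $K\in\Omega(v_i,v_i')$ put
\[
\tau_i(K)=\int_{v_i'}K\big|_{v_i=t_iv_i'} .
\]
This functional vanishes on exact forms. On the locus $v=tv'$, $a=b=0$, the $g_j$ are just the entries of $(v',b')$. Therefore
\begin{equation}\label{eq:trace}
(\tau_1\otimes\dots\otimes\tau_n)(\Gamma_0)=\pm1 .
\end{equation}

\smallskip
\emph{Step 2. Leading terms.}
Define $\varpi(2j)=j(k-1)/k$ and $\varpi(2j+1)=\varpi(2j)+1/k$. Since $k\ge3$, we have $\varpi(s+s')\ge\varpi(s)+\varpi(s')$, and
\begin{equation}\label{eq:wt}
\varpi(s)<s/2\quad(s\ge1),\qquad\quad \varpi(s)-\varpi(1)<\lfloor s/2\rfloor\quad(s\ge2).
\end{equation}
Let $C_i^{(s)}$ be the part of $C_i$ of degree $s$ in $(a_i,b_i)$. Give $\hbar^jC_i^{(s)}$ the \emph{weight} $j+\varpi(s)$, and add weights in tensor products. The weight of a general element is the least weight of its terms. Its \emph{initial form} is the sum of the terms of that weight.

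Every monomial of $V'$ has weight at least $1$. Indeed, either its degree in $(a,b)$ is at least $k$, or by (V1) its weight is at least $\varpi(2)+\varpi(1)=1$. By superadditivity $\Theta$ has weight at least $0$.

Put $s_i=1$ for $i\le k$ and $s_i=0$ for $i>k$. The subspace $\hbar^{-1}\bigotimes_iC_i^{(s_i)}$ has weight $0$. By (V1) and (V2), the component of $\Theta$ in it is $-\hbar^{-1}h(m_1,\dots,m_k)\,\Gamma_0$.

Let $\cN_i\subset C_i^{(s_i)}$ be the space of all $Z$ such that $\hbar^{-1}Z$ is the component in $\hbar^{-1}C_i^{(s_i)}$ of some element of $\cA_i$ of weight at least $\varpi(s_i)-1$. It is graded by form degree and preserved by $\g$. We claim that
\begin{equation}\label{eq:member}
h(m_1,\dots,m_k)\,\Gamma_0\ \in\ \sum_iC_1^{(s_1)}\otimes\dots\otimes\cN_i\otimes\dots\otimes C_n^{(s_n)} .
\end{equation}

To see this, choose a basis of the free module $\cA_i$ with the largest possible sum of weights. It exists because the sum lies in $\frac1k\Z$ and is at most the weight of the exterior product of the basis, which does not depend on the basis. The initial forms of this basis are linearly independent over $\F_p[\hbar^{\pm1}]$. Otherwise a homogeneous relation, normalized so that the least power of $\hbar$ in its coefficients is $\hbar^0$, would let us raise the weight of one basis element.

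Expand $\Theta$ in the products of these bases, using \eqref{eq:Theta}. The initial forms of the products are independent, so every term of the expansion has weight at least $0$. Hence $\hbar^{-1}h\,\Gamma_0$ is a linear combination of tensors
\[
\hbar^{j}\,(\hbar^{j_1}Z_1)\otimes\dots\otimes(\hbar^{j_n}Z_n),\qquad j\ge0,\quad j+j_1+\dots+j_n=-1,
\]
where $\hbar^{j_i}Z_i$ is the part of degree $s_i$ of the initial form of a basis element. The exponents are integers, so some $j_i\le-1$. Multiplying that basis element by $\hbar^{-1-j_i}$ shows that $Z_i\in\cN_i$. This proves \eqref{eq:member}.

\smallskip
\emph{Step 3. Elements of $\cN_i$ are nilpotent operators.}
Fix $i$ and drop it from the variables. Let $r$ be the number of scalar variables in $v$. To the entry $a_{jl}$ associate the derivation $\partial/\partial b_{lj}$, and to a monomial $a^\mu$ the corresponding operator $\partial^\mu$. An element $\Xi=\sum K_{\mu\nu}a^\mu b^\nu\in C_i((\hbar))$ of form degree $r$ acts on $(\Omega(v)\otimes C(b))((\hbar))$ by
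\[
\Op(\Xi)(\psi\otimes f)=\sum_{\mu,\nu}\Big(\int_{v'}K_{\mu\nu}\wedge\psi(v')\Big)\otimes b^\nu\,\hbar^{|\mu|}(\partial^\mu f)(0).
\]
This operator preserves form degree. Suppose that $\Xi=\int_{b'}\Exp(\Phi_i)\sum a^\mu\omega_\mu\in\cA_i$, with $\omega_\mu$ independent of $a$. The factor $\Exp(\tr ab')$ produces the Taylor expansion of $f(b')$. So
\[
\Op(\Xi)\Psi=\pm\Exp(W)\sum_\mu\int_{v',b'}\omega_\mu\wedge\big(\Exp(-W)\,\hbar^{|\mu|}\partial^\mu\Psi\big)(v',b').
\]
The lattice $\Exp(W)\cdot(\Omega(v)\otimes C(b))[[\hbar]]$ is preserved by the operators $\hbar\,\partial/\partial b_{lj}$. The formula shows that it is preserved by $\Op(\Xi)$. Therefore the characteristic polynomial of $\Op(\Xi)$ has coefficients in $\F_p[[\hbar]]$.

Now let $Z\in\cN_i$ have form degree $r$, and take $\Xi\in\cA_i$ of the same form degree as in the definition of $\cN_i$. Adjoin $\hbar^{1/2}$ and use the basis $\hbar^{-|\nu|/2}b^\nu$ in the second factor. A term of $\Xi$ in $\hbar^jC_i^{(s)}$ then acts as $\hbar^{j+s/2}$ times a constant matrix. The terms that occur satisfy $j+\varpi(s)\ge\varpi(s_i)-1$. There are two cases.

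If $s_i=0$, the first inequality of \eqref{eq:wt} gives $j+s/2>-1$ for every term except $\hbar^{-1}Z$.

If $s_i=1$, then $j+s/2\ge0$ for every term except $\hbar^{-1}Z$. This is clear for $s\le1$. For $s\ge2$ the second inequality of \eqref{eq:wt} gives $j>-1-\lfloor s/2\rfloor$, and $j$ is an integer.

In both cases $\hbar^{1-s_i/2}\Op(\Xi)$ has entries in $\F_p[[\hbar^{1/2}]]$. Its reduction modulo $\hbar^{1/2}$ is the operator $\Op_1(Z)$ obtained from $\Op(Z)$ by setting $\hbar=1$. All coefficients of its characteristic polynomial, except the leading one, are divisible by $\hbar^{1/2}$. Hence $\Op_1(Z)$ is nilpotent.

\smallskip
\emph{Step 4. Traces.}
A closed form $K\in\Omega(v,v')$ of degree $r$ induces an endomorphism $K_*$ of $H^*\Omega(v)$, by $\psi\mapsto\int_{v'}K\wedge\psi(v')$. It depends only on the class of $K$. Expanding this class in the exterior basis gives
\[
\tau_i(K)=\sum_j\pm\,t_i^{\,j}\,\tr\big(K_*\,|\,H^j\Omega(v)\big),
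\]
with signs depending only on $j$ and $r$. In particular $\tau_i(K)=0$ if $K_*$ is nilpotent.

Let $\overline{\cN}_i\subset H^r(C_i^{(s_i)})$ be the space of classes of closed elements of $\cN_i$ of form degree $r$. If $s_i=0$, step 3 shows that $\sigma_i:=\tau_i$ vanishes on $\overline{\cN}_i$.

Suppose that $s_i=1$. On the span of the classes $[K]\otimes\ell(m_i)$, where $\ell\in\g^*$, define
\[
\sigma_i\big([K]\otimes\ell(m_i)\big)=\tau_i(K)\,\ell(e_i).
\]
We claim that $\sigma_i$ vanishes on the intersection of this span with $\overline{\cN}_i$. The intersection is preserved by $\g$. By Cartan's formula $\g$ acts trivially on $H^*\Omega(v,v')$, so it acts only on $\ell$.

Since $p>k$, the module $\g^*$ is the direct sum of the line spanned by the trace and an absolutely simple nontrivial module. The latter contains the functional $\ell_0(m)=m_{11}-m_{22}$. As $\tr e_i=0$, the density theorem gives an element of the enveloping algebra which acts on $\g^*$ by $\ell\mapsto\ell(e_i)\ell_0$. So if $\sum_j[K_j]\otimes\ell_j(m_i)$ lies in $\overline{\cN}_i$, then so does $[K]\otimes\ell_0(m_i)$, where $K=\sum_j\ell_j(e_i)K_j$.

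Represent the last class by a closed $Z\in\cN_i$. The nilpotent operator $\Op_1(Z)$ induces $K_*\otimes D$ on $H^*\Omega(v)\otimes C(b)$. Because $m_i=\pm a_i\pm b_i$, the operator $D$ satisfies
\[
D(1)=\pm\ell_0(b),\qquad D(\ell_0(b))=\pm2 .
\]
Thus $D$ is not nilpotent, and so $K_*$ is. It follows that $\sum_j\tau_i(K_j)\ell_j(e_i)=\tau_i(K)=0$, which proves the claim.

In either case, extend $\sigma_i$ to a functional on $H^r(C_i^{(s_i)})$ vanishing on $\overline{\cN}_i$. Regard it as a functional on closed elements. Extend it further to $C_i^{(s_i)}$ so that it vanishes on $\cN_i$ and in form degrees other than $r$.

The functional $\sigma=\sigma_1\otimes\dots\otimes\sigma_n$ kills $h\,\Gamma_0$, by \eqref{eq:member}. On the other hand $\sigma$ kills exact elements, so we may compute its value after replacing $\Gamma_0$ by a sum of products of closed forms. By \eqref{eq:trace} and (V2),
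\[
\sigma(h\,\Gamma_0)=h(e_1,\dots,e_k)\,(\tau_1\otimes\dots\otimes\tau_n)(\Gamma_0)\ne0 .
\]
This contradiction proves the lemma.
\end{proof}

\begin{remark}
The free group enters through the disjointness of the $Y_i$, which gives the tensor product in \eqref{eq:Theta}. For this reason the argument does not decide whether the Whitehead double of the Borromean rings is topologically slice when no condition is imposed on the group of the complement. Nondegeneracy enters through \eqref{eq:hom}, which allows the solution to be written as a function of $v-tv'$ and so gives \eqref{eq:trace}. We do not know how to carry out the argument without it. The literature \cite{FL,K1} presents the $A$-$B$ slice problem as equivalent to the surgery problem; that equivalence is neither used nor reproved here.
\end{remark}

\end{document}
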